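\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\def\R{\mathbb{R}}
\def\pa{\partial}
\def\ep{\varepsilon}
\def\hn{\widehat\nabla}
\def\hD{\widehat D}
\def\cH{\mathcal{H}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\capa}{cap}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{rema}{Remark}
\numberwithin{equation}{section}

\title[A hoop inequality for trapped surfaces]{A hoop inequality for trapped
surfaces and low regularity initial data for Einstein's equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a trapped surface in initial data on $\R^3$ satisfying the
dominant energy condition requires an energy proportional to its diameter.
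No symmetry or gauge condition is assumed. The energy is either the ADM energy
plus $\|k\|_{L^2}^2$, or the $H^1$ energy in a ball around the surface, and the
constant depends only on the Sobolev or ellipticity constant of the metric.
This is a form of the necessity half of Thorne's hoop conjecture. We also answer
a question of Luk and Moschidis: uniformly elliptic vacuum data that are small
in the critical space $H^{3/2}\times H^{1/2}$ contain no trapped surface.
Counterexamples show that neither the exponent nor the ellipticity can be given
up.
\end{abstract}

\maketitle

\section{Introduction}

Initial data for Einstein's equations consist of a Riemannian metric $g$ and a
symmetric tensor $k$. They determine the energy and momentum densities through
the constraint equations
\begin{equation}\label{eq:constraints}
2\mu=R+(\tr k)^2-|k|^2,\qquad J=\dv\big(k-(\tr k)g\big).
\end{equation}
The data are vacuum if $\mu=0$ and $J=0$, and they satisfy the dominant energy
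condition if $\mu\geq|J|$. All data in this paper are smooth. Only their size
is measured in low regularity norms.

The low regularity problem is to decide for which $s$ a bound on $(g,k)$ in
$H^s\times H^{s-1}$ controls the development. Klainerman--Rodnianski \cite{KR}
and Smith--Tataru \cite{ST} treated $s>2$, and
Klainerman--Rodnianski--Szeftel \cite{KRS} reached $s=2$ in a geometric
formulation. Ettinger--Lindblad \cite{EL} showed that in wave coordinates a
solution can leave $H^2$ at once. The curvature of their solution stays in
$L^2$, so what breaks down there is the coordinate system.

An obstruction that no coordinates can remove is a trapped surface, by
Penrose's theorem \cite{P}. By scaling, data that are small in $H^s$ with
$s<3/2$ can contain one. Luk--Moschidis \cite{LM} proved that data that are
small in $B^{3/2}_{2,1}\times B^{1/2}_{2,1}$ cannot. For
$H^{3/2}\times H^{1/2}$ they gave counterexamples without the constraints, and
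with a large scalar field. They asked what happens in vacuum without symmetry.

We show that the relevant quantity is the energy, which involves only one
derivative of $g$. Let $S\subset\R^3$ be a smooth closed connected embedded
surface. It bounds a bounded connected open set $\Omega$, and we let $\nu$ be
the unit normal pointing out of $\Omega$. We call $S$ \emph{trapped} if
\begin{equation}\label{eq:trapped}
\theta:=H+\tr_S k\leq 0,\qquad\text{where}\quad H=\dv_S\nu .
\end{equation}
This includes marginally trapped surfaces, and surfaces trapped in the sense of
Penrose, for which $\tr_Sk\pm H<0$. We measure nondegeneracy of the metric
either in coordinates, by
\begin{equation}\label{eq:elliptic}
\Lambda^{-1}\delta_{ij}\leq g_{ij}\leq\Lambda\delta_{ij},
\end{equation}
or intrinsically, by the constant in the Sobolev inequality
\begin{equation}\label{eq:sobolev}
\|w\|_{L^6(\R^3,g)}^2\leq A\,\|\nabla w\|_{L^2(\R^3,g)}^2,
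\qquad w\in C_c^\infty(\R^3).
\end{equation}
Asymptotically flat means that for some $q>1/2$ we have
$\pa^\beta(g-\delta)=O(|x|^{-q-|\beta|})$ for $|\beta|\le2$ and
$\pa^\beta k=O(|x|^{-q-1-|\beta|})$ for $|\beta|\le1$, and that $\mu,J\in L^1$.

\begin{theorem}\label{th:hoop}
Let $S$ be a trapped surface in data satisfying the dominant energy condition.

\textup{(a)} If the data are asymptotically flat on $\R^3$, with ADM energy $E$,
and satisfy \eqref{eq:sobolev}, then
\begin{equation}\label{eq:hoop}
\diam_g S\leq C_A\Big(E+\int_{\R^3\setminus\Omega}|k|^2\,dv_g\Big).
\end{equation}
Here the diameter is taken with respect to the distance of $(\R^3,g)$, and
$C_A$ depends only on $A$.

\textup{(b)} Let $d$ be the Euclidean diameter of $S$ and let $x_0\in\Omega$. If
the data are defined on the ball $B(x_0,2d)$ and satisfy \eqref{eq:elliptic}
there, then
\begin{equation}\label{eq:local}
\int_{B(x_0,2d)}\big(|\pa g|^2+|k|^2\big)\,dx\geq c_\Lambda\, d,
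\end{equation}
where $c_\Lambda>0$ depends only on $\Lambda$.
\end{theorem}

\begin{rema}
Both inequalities are scale invariant. Nothing is assumed about the shape,
genus or stability of $S$, or about $\tr k$. For time symmetric data
\eqref{eq:hoop} reads $\diam_gS\leq C_AE$.
\end{rema}

Thorne's hoop conjecture \cite{T} says that a horizon forms when, and only
when, a mass $M$ is confined to a region whose circumference in every direction
is at most about $4\pi M$. A sufficient condition of this type is due to
Schoen--Yau \cite{SY}. The necessary conditions on the linear size that we know
of concern special geometries, such as spherically symmetric or conformally
flat ones \cite{BMM,F,M}. For general data, Penrose inequalities bound an area
\cite{HI,B,ABKK} and mass--capacity inequalities bound a capacity \cite{B,H1}.
Neither quantity controls the length of a thin spindle, and spindles are the
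case that the conjecture is about. Theorem \ref{th:hoop} controls the length.

By H\"older's inequality the left side of \eqref{eq:local} is at most
$Cd\,(\|\pa g\|_{L^3}^2+\|k\|_{L^3}^2)$. Since $H^{1/2}\subset L^3$, part (b)
excludes trapped surfaces of every size in uniformly elliptic data on $\R^3$
that satisfy the dominant energy condition and are small in
$\dot H^{3/2}\times \dot H^{1/2}$. On a ball, which is the setting of the
examples in \cite{LM}, the surface may also come close to the boundary. This is
excluded when the matter is small.

\begin{theorem}\label{th:critical}
For every $\Lambda$ there is $\ep>0$ with the following property. Data on the
unit ball $B_1$ that satisfy the dominant energy condition,
\eqref{eq:elliptic} and
\begin{equation}\label{eq:small}
\|\pa g\|_{L^3(B_1)}+\|k\|_{L^3(B_1)}+\|\mu\|_{L^{3/2}(B_1)}\leq\ep
\end{equation}
contain no trapped surface. In particular this applies to vacuum data that
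satisfy \eqref{eq:elliptic} and are sufficiently close to $(\delta,0)$ in
$H^{3/2}(B_1)\times H^{1/2}(B_1)$.
\end{theorem}

Smallness in $H^{3/2}$ does not imply \eqref{eq:elliptic}, and the answer to the
question of Luk and Moschidis depends on exactly this point.

\begin{prop}\label{pr:counter}
For every $\ep>0$ there are asymptotically flat vacuum data on $\R^3$ with
\begin{equation}\label{eq:counter}
\|g-\delta\|_{H^{3/2}(B_1)}+\|k\|_{H^{1/2}(B_1)}\leq\ep
\end{equation}
that contain a sphere $S\subset B_\ep$ with $\tr_Sk\pm H<0$. If the norms are
replaced by $H^s\times H^{s-1}$ with $1\le s<3/2$, the data can be chosen to
satisfy \eqref{eq:elliptic} with $\Lambda$ independent of $\ep$.
\end{prop}

These results have limits. They concern a single slice, and they do not decide
whether the evolution is well posed for $3/2<s<2$. Trapped surfaces do form in
evolution \cite{Ch,AL}; Theorem \ref{th:hoop} says what must happen to the
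energy on any nondegenerate slice that contains one. Nor is \eqref{eq:hoop} the
full hoop conjecture, since the constant is not sharp and we have not removed
the term with $k$.

The proof has two steps. Let $\capa\Omega$ be the infimum of
$\int|\nabla w|^2dv_g$ over compactly supported Lipschitz functions $w$ with
$w=1$ on $\Omega$. We show that
\begin{equation}\label{eq:twosteps}
\capa\Omega\lesssim E+\|k\|_{L^2}^2,\qquad
\diam_g\Omega\lesssim\capa\Omega+\|k\|_{L^2}^2 .
\end{equation}
The first inequality uses Witten's spinors \cite{Wi,GHHP}. For $k=0$
inequalities of this kind are due to Herzlich \cite{H1} and Bray \cite{B}. The
second inequality is the main new point, and it is false for general sets. We
apply the level set method of Stern \cite{S}, Bray--Kazaras--Khuri--Stern
\cite{BKKS} and Hirsch--Kazaras--Khuri \cite{HKK} to a capacitary potential of
$\Omega$, much as was done for Green's functions in \cite{MW,AMO}. This bounds
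the Dirichlet energy of the logarithm of the gradient of the potential, where
that gradient is large. An iteration in the style of De Giorgi then shows that
this energy, or the volume, concentrates around every point of $\Omega$ at some
scale.

\section{The heuristic argument and the integral identities}

\subsection{The model problem}
This subsection is only motivation. Let $k=0$, and suppose that $\Omega$ is
a tube of length $d$ and radius $a\ll d$ in a nearly flat metric. At distance
$r$ from the axis its capacitary potential is roughly
$f=\log(d/r)/\log(d/a)$. Hence
\[
\capa\Omega\sim\frac{d}{\log(d/a)},\qquad
\int\frac{|\nabla^2f|^2}{|\nabla f|}\sim\frac{d}{a\log(d/a)} .
\]
The capacity can be much smaller than $d$, so the first inequality in
\eqref{eq:twosteps} is not enough. However, we will see that the second
integral is at most $8\pi$ when the boundary is trapped. So the tube cannot be
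thin. The difficulty is to argue in this way for a set of arbitrary shape, with
errors involving $k$ that are controlled only in $L^2$.

\subsection{The level set inequality}
For a function $u$ set
\[
\cH=\nabla^2u+k\,|\nabla u| .
\]
Following \cite{HKK} we consider the equation $\tr\cH=0$, that is
\begin{equation}\label{eq:harmonic}
\Delta u+(\tr k)|\nabla u|=0 .
\end{equation}
Where $\nabla u\neq0$, let $Y=\nabla|\nabla u|+k(\nabla u,\cdot)
=\cH(\nabla u/|\nabla u|,\cdot)$. Bochner's formula, the Gauss equation and
\eqref{eq:constraints} give
\[
\dv Y=\frac{|\cH|^2}{2|\nabla u|}+\mu|\nabla u|+J(\nabla u)-\kappa|\nabla u|,
\]
where $\kappa$ is the Gauss curvature of the level set. Almost everywhere on
$\{\nabla u=0\}$ we have $\cH=0$, and we set $|\cH|^2/|\nabla u|=0$ there.
We use the integrated form of this identity from \cite[Sections 3 and 4]{HKK},
where the critical points are dealt with.

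\begin{lemma}[\cite{HKK}]\label{lm:HKK}
Let $W$ be a compact connected oriented $3$-manifold with smooth boundary
$\pa_0W\sqcup\pa_1W$, both parts nonempty, and outward normal $n$. There is a
solution $u\in C^{2,\alpha}(W)$ of \eqref{eq:harmonic} with $u=i$ on $\pa_iW$.
Almost every $t\in(0,1)$ is a regular value, and
\begin{equation}\label{eq:HKK}
\int_W\Big(\frac{|\cH|^2}{2|\nabla u|}+\mu|\nabla u|+J(\nabla u)\Big)
\leq 2\pi\int_0^1\chi(\{u=t\})\,dt+\int_{\pa W}Y(n),
\end{equation}
where $\chi$ is the Euler characteristic.
\end{lemma}

We can read \eqref{eq:harmonic} as a linear equation with a bounded first order
coefficient. So the maximum principle applies, and $\nabla u\neq0$ on $\pa W$ by
Hopf's lemma.

\subsection{Witten's identity}
Let $M=\R^3\setminus\Omega$. We use Dirac spinors with values in
$\mathbb{C}^4$. An orthonormal frame $e_1,e_2,e_3$ acts by anticommuting
skew-Hermitian matrices with square $-1$, and $e_0$ is parallel and Hermitian,
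has square $1$ and anticommutes with the $e_i$. Set
\[
\hn_i=\nabla_i+\tfrac12k_{ij}e_je_0,\qquad \hD=e_i\hn_i,
\]
so that
\begin{equation}\label{eq:kato}
|\nabla\psi|\leq|\hn\psi|+\tfrac12|k||\psi| .
\end{equation}
On $S$ we impose the boundary condition
\begin{equation}\label{eq:bc}
\nu e_0\psi=\psi .
\end{equation}
The vector field $X_\psi^j=\la e_je_0\psi,\psi\ra$ satisfies
$|X_\psi|\leq|\psi|^2$. We quote three standard facts; see \cite{GHHP,H2,BC} and
\cite[Chapter 8]{L}.

\smallskip
(W1) Suppose that $\psi$ satisfies \eqref{eq:bc} and that $\hn\psi=0$ outside a
compact set. Then
\begin{equation}\label{eq:witten}
\int_M\Big(|\hn\psi|^2-|\hD\psi|^2+\tfrac12\big(\mu|\psi|^2+J(X_\psi)\big)\Big)
=\tfrac12\int_S\theta\,|\psi|^2 .
\end{equation}

(W2) The condition \eqref{eq:bc} is elliptic and self-adjoint for $\hD$. That
is, let $\eta\in L^2_{loc}(M)$, let $\xi$ be smooth, and suppose that
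$\int\la\eta,\hD\phi\ra=\int\la\xi,\phi\ra$ for all smooth compactly supported
$\phi$ satisfying \eqref{eq:bc}. Then $\eta$ is smooth up to $S$, satisfies
\eqref{eq:bc}, and $\hD\eta=\xi$.

(W3) Let the data be asymptotically flat with energy--momentum $(E,P)$, let
$\mu\geq|J|$ on $M$ and let $\theta\le0$. For each spinor $\psi^\infty$ that is
constant in the asymptotic frame there is a smooth solution of $\hD\psi=0$ and
\eqref{eq:bc} such that $\psi-\psi^\infty\in L^6$ near infinity and
\[
\int_M|\hn\psi|^2\leq4\pi\big(E|\psi^\infty|^2+P(X_{\psi^\infty})\big).
\]
The matrices $e_je_0$ are traceless. So the term with $P$ drops out when we sum
over an orthonormal basis $\psi_1^\infty,\dots,\psi_4^\infty$.

\section{The estimates outside the trapped surface}\label{sc:outside}

In this section we prove \eqref{eq:twosteps}, in a form that can be used again
for the local results. We assume that $(g,k)$ is given on $\R^3$, that
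\eqref{eq:sobolev} holds and that $S$ is trapped. We also assume that the data
are either asymptotically flat, or have constant $g$ and $k=0$ outside a compact
set. The energy condition is not assumed yet. Norms, balls $B_g(x,r)$ and
volumes $|\cdot|$ refer to $g$, and $\|\cdot\|$ is the norm of $L^2(M)$. Set
\begin{equation}\label{eq:ell}
\ell=\capa\Omega+\|k\|^2 .
\end{equation}
This is positive by \eqref{eq:sobolev}.

Fix a compactly supported Lipschitz function $w$ with $0\leq w\leq1$, $w=1$ on
$\Omega$ and $\|\nabla w\|^2\leq2\capa\Omega$. Take a coordinate ball $B_\rho$
so large that it contains the support of $w$ and the closed
$\ell$-neighbourhood of $\Omega$, and so that $\theta>0$ on $\pa B_\rho$. Let
$u$ be the function of Lemma \ref{lm:HKK} on $W=\overline{B_\rho}\setminus\Omega$,
with $u=0$ on $S$ and $u=1$ on $\pa B_\rho$. Let $f=1-u$, extended by $1$ to
$\Omega$ and by $0$ outside $B_\rho$.

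Theorem \ref{th:hoop}(a) rests on three lemmas.

\begin{lemma}\label{lm:hessian}
We have $\|\nabla f\|^2\leq5\ell$ and
\begin{equation}\label{eq:hessian}
\int_W\Big(\frac{|\cH|^2}{2|\nabla u|}+\mu|\nabla u|+J(\nabla u)\Big)\leq4\pi .
\end{equation}
\end{lemma}

\begin{lemma}\label{lm:diameter}
If $\int_W|\cH|^2/|\nabla u|\leq16\pi$, then $\diam_g\Omega\leq C_A\ell$.
\end{lemma}

\begin{lemma}\label{lm:capacity}
Let $\psi_1,\dots,\psi_4$ be smooth spinors on $M$ that satisfy \eqref{eq:bc}.
Suppose that $\psi_a-\psi_a^\infty\in L^6$ near infinity, where the
$\psi_a^\infty$ are orthonormal. Then
\[
\capa\Omega\leq8\sum_{a=1}^4\|\hn\psi_a\|^2+8\|k\|^2 .
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:hoop}(a)]
By the dominant energy condition and \eqref{eq:hessian} we have
$\int_W|\cH|^2/|\nabla u|\leq8\pi$, so Lemma \ref{lm:diameter} applies. By (W3)
and Lemma \ref{lm:capacity}, $\ell\leq128\pi E+9\|k\|^2$.
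\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:hessian}]
We have $\Delta f=(\tr k)|\nabla f|$ in $W$. The function $f-w$ vanishes on
$\pa W$ and $|f-w|\leq1$. Multiplying by it and integrating by parts gives
\[
\|\nabla f\|^2\leq\big(\|\nabla w\|+\sqrt3\,\|k\|\big)\|\nabla f\| .
\]
Hence $\|\nabla f\|^2\leq5\ell$.

Next, $\{u=t\}$ is connected for every regular value $t\in(0,1)$. Indeed, each
component is a closed surface, and bounds a region in $B_\rho$. As
$\overline\Omega$ is connected, this region either contains $\overline\Omega$ or
is disjoint from it. In the second case $u\equiv t$ in the region by the maximum
principle, which is impossible for a regular value. So every component encloses
$\Omega$. Two such components would be nested, and $u$ would be constant
between them. Therefore $\chi(\{u=t\})\leq2$.

On each component of $\pa W$ let $\nu=\nabla u/|\nabla u|$, which is the normal
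pointing towards infinity. Since $\cH$ is traceless,
\[
Y(\nu)=\cH(\nu,\nu)=-\tr_{\pa W}\cH=-|\nabla u|\,\theta .
\]
On $S$ we have $n=-\nu$ and $\theta\leq0$. On $\pa B_\rho$ we have $n=\nu$ and
$\theta>0$. Thus $Y(n)\leq0$ on $\pa W$, and \eqref{eq:hessian} follows from
\eqref{eq:HKK}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:diameter}]
On $W$ define the Lipschitz function
\[
\varphi=\log_2\max\big(1,\ell|\nabla u|\big).
\]
Its gradient vanishes almost everywhere on $\{\ell|\nabla u|\leq1\}$. Elsewhere
\[
|\nabla\varphi|\leq2\frac{|\nabla^2u|}{|\nabla u|}
\leq2\Big(\frac{|\cH|}{|\nabla u|}+|k|\Big),
\qquad\frac1{|\nabla u|}\leq\ell .
\]
Hence
\begin{equation}\label{eq:phi}
\int_W|\nabla\varphi|^2\leq8\big(16\pi\ell+\|k\|^2\big)\leq C\ell .
\end{equation}
For $j=0,1,2,\dots$ let
\[
r_j=4^{-j}\ell,\qquad t_j=\tfrac34-2^{-j-2},\qquad
U_j=\{f>t_j\}\cup\{x\in W;\ \varphi(x)>j\}.
\]
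Every $U_j$ contains $\Omega$. By \eqref{eq:sobolev} and Lemma
\ref{lm:hessian},
\begin{equation}\label{eq:U0}
|U_0|\leq2^6\int f^6+\ell^2\|\nabla f\|^2\leq C_A\ell^3 .
\end{equation}
Consider the measure
\[
d\sigma=\big(|\nabla\varphi|^2\,1_W+\ell^{-2}\,1_{U_0}\big)\,dv_g .
\]
By \eqref{eq:phi} and \eqref{eq:U0} its total mass is at most $C_A\ell$. We claim
that there is $\gamma=\gamma(A)>0$ such that
\begin{equation}\label{eq:claim}
\text{for each $x\in\Omega$ there is $j$ with }\
\sigma\big(B_g(x,r_j)\big)>\gamma r_j .
\end{equation}

Fix $x\in\Omega$, write $B^j=B_g(x,r_j)\subset B_\rho$, and set
\[
v_j=r_j^{-3}|U_j\cap B^j|,\qquad
p_j=r_j^{-1}\int_{B^j\cap W}|\nabla\varphi|^2 .
\]
Define $w_j=1$ on $\Omega$, and on $W$ let
\[
w_j=\min\Big(1,\ \max\big(0,\ 2^{j+3}(f-t_j),\ \varphi-j\big)\Big).
\]
Since $t_{j+1}-t_j=2^{-j-3}$, we have $w_j=1$ on $U_{j+1}$, and $w_j=0$ outside
$U_j$. In particular $w_j=1$ in a neighbourhood of $\overline\Omega$, so $w_j$ is
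Lipschitz on all of $B_\rho$. This is why no information on the shape of $S$ is
needed. Where $w_j<1$ we have $\varphi<j+1$, and hence
$|\nabla f|\leq2^{j+1}/\ell$. It follows that almost everywhere
\[
|\nabla w_j|\leq16\,r_j^{-1}\,1_{U_j}+|\nabla\varphi|\,1_W .
\]
Let $\zeta_j$ be a Lipschitz cutoff that equals $1$ on $B^{j+1}$, vanishes
outside $B^j$ and satisfies $0\le\zeta_j\le1$ and $|\nabla\zeta_j|\leq2/r_j$.
Applying \eqref{eq:sobolev} to $\zeta_jw_j$ gives
\[
\tfrac14\,r_j\,v_{j+1}^{1/3}=|U_{j+1}\cap B^{j+1}|^{1/3}
\leq A\,r_j\,(648\,v_j+2p_j).
\]
Thus
\begin{equation}\label{eq:iteration}
v_{j+1}\leq C_1(v_j+p_j)^3,\qquad C_1=(2592A)^3 .
\end{equation}
Choose $\gamma<1$ with $8C_1\gamma^2\leq1$. If \eqref{eq:claim} fails at $x$,
then $v_0\leq\gamma$, and $p_j\leq\gamma$ for all $j$. By \eqref{eq:iteration}
and induction, $v_j\leq\gamma$ for all $j$. But $\Omega$ is open, so
$B^j\subset\Omega\subset U_j$ for large $j$ and $v_j\to4\pi/3$. This
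contradiction proves \eqref{eq:claim}.

By Vitali's covering lemma we can select disjoint balls $B_g(x_i,s_i)$ from
\eqref{eq:claim} such that the balls $B_g(x_i,5s_i)$ cover $\Omega$. Then
\[
\sum_i s_i\leq\gamma^{-1}\sigma(\R^3)\leq C_A\ell .
\]
The distance from any fixed point maps the connected set $\Omega$ onto an
interval, which is covered by intervals of lengths $10s_i$. Hence
$\diam_g\Omega\leq10\sum s_i\leq C_A\ell$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:capacity}]
Let $\tilde\psi_a=\psi_a/\max(1,|\psi_a|)$. Then $|\tilde\psi_a|\leq1$, and by
\eqref{eq:kato}
\[
|\nabla\tilde\psi_a|\leq\frac{|\nabla\psi_a|}{\max(1,|\psi_a|)}
\leq|\hn\psi_a|+\tfrac12|k| .
\]
Set
\[
v=1-|\tilde\psi_1\wedge\tilde\psi_2\wedge\tilde\psi_3\wedge\tilde\psi_4| .
\]
On $S$ the four spinors lie in the two dimensional eigenspace \eqref{eq:bc}, so
$v=1$ there. We extend $v$ by $1$ to $\Omega$. Since $\nabla$ is unitary,
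\[
|\nabla v|\leq\sum_a|\hn\psi_a|+2|k|\qquad\text{on }M.
\]
Near infinity $|v|\leq\sum_a|\psi_a-\psi^\infty_a|\in L^6$. If we cut $v$ off at
radius $r$, then by H\"older's inequality the term with the gradient of the
cutoff is $O(\|v\|_{L^6(|x|>r)})$ in $L^2$, which tends to zero. Therefore
$\capa\Omega\leq\|\nabla v\|^2$, and the lemma follows.
\end{proof}

\section{Taking into account the boundary of the ball}

We now prove Theorem \ref{th:hoop}(b) and Theorem \ref{th:critical} together.
The data are given only on a bounded set, and we extend them to be flat near
infinity. This violates the energy condition, but the divergence structure of
the constraints makes the violation harmless. Constants in this section depend
only on $\Lambda$.

Suppose that there is a trapped surface $S$. After a translation and the scaling
$(g,k)\mapsto(g(dx),d\,k(dx))$ we may assume that $0\in\Omega$ and that $S$ has
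Euclidean diameter $1$. Thus $\overline\Omega\subset B_1$. Write
$a=|\pa g|+|k|$. We will reach a contradiction, for small $\ep>0$, in each of
the following cases.

\smallskip
\emph{Case 1.} The data are defined on $B_2$ and $\|a\|_{L^2(B_2)}\leq\ep$.

\emph{Case 2.} The data are defined on a ball $B'\supset\overline\Omega$ and
satisfy \eqref{eq:small} there.
\smallskip

\noindent These cases cover the two statements, since the norms in
\eqref{eq:small} are scale invariant.

\begin{lemma}\label{lm:extension}
There is an open convex set $K$ with $\overline\Omega\subset K\subset B_2$ that
contains a ball of radius $1/2$, and there are smooth data on $\R^3$, again
denoted by $(g,k)$, with the following properties. They agree with the given
data near $\overline K$, they satisfy \eqref{eq:elliptic}, and outside $B_4$ the
metric is constant and $k=0$. With $G=B_5\setminus\overline K$ we have
\begin{equation}\label{eq:extension}
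\|a\|_{L^3(G)}+\|k\|_{L^2(\R^3)}\leq C\ep,
\end{equation}
and for every Lipschitz function $N$ and Lipschitz vector field $X$ on $G$,
\begin{equation}\label{eq:violation}
\Big|\int_G\big(\mu N+J(X)\big)\,dv_g\Big|\leq C\ep\,\|(N,X)\|_{W^{1,3/2}(G)} .
\end{equation}
\end{lemma}

\begin{proof}
In Case 1 choose $r\in(1,2)$ with $\|a\|_{L^2(\pa B_r)}\leq\ep$ and let $K=B_r$.
Let $h$ be the Euclidean harmonic extension to $K$ of the components of
$g|_{\pa K}$, and let $\bar g=h(0)$. Since the harmonic extension maps
$H^1(\pa K)$ to $H^{3/2}(K)\subset W^{1,3}(K)$, we get
\begin{equation}\label{eq:h}
\|h-\bar g\|_{W^{1,3}(K)}\leq C\ep .
\end{equation}

In Case 2 take a ball $B''$ with $\overline\Omega\subset B''\Subset B'$ and let
$K=B''\cap B_1$. The radius of $B''$ is at least $1/2$ and $0\in B''$. Shrinking
$B''$ towards $0$ shows that $K$ contains a ball of radius $1/2$. Let $h=g$ and
let $\bar g$ be its mean over $K$. Then \eqref{eq:h} holds by Poincar\'e's
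inequality.

In both cases $h$ and $\bar g$ are averages of values of $g$, so they satisfy
\eqref{eq:elliptic}, and $h=g$ on $\pa K$. A radial map with uniform
bi-Lipschitz bounds takes $K$ to a ball. Hence the Sobolev, Poincar\'e and
extension inequalities on $G$ and on $\R^3\setminus K$ hold with uniform
constants. There is also a uniformly bi-Lipschitz reflection $\iota$ of
$\overline G$ into $\overline K$ that fixes $\pa K$. Let $0\le\zeta\le1$ be a
cutoff equal to $1$ on $B_2$ and supported in $B_3$. Define the Lipschitz metric
\[
g'=g\quad\text{on }K,\qquad
g'=\bar g+\zeta\,(h\circ\iota-\bar g)\quad\text{outside }K .
\]
It satisfies \eqref{eq:elliptic} and $\|\pa g'\|_{L^3(G)}\leq C\ep$.

Let $g'_\tau$ be its mollification at scale $\tau$. Let $0\le\zeta_\tau\le1$ be
equal to $1$ near $\overline K$ and supported within distance $\tau$ of $K$,
with $|\pa\zeta_\tau|\leq C/\tau$. The new data are
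\[
\big(\zeta_\tau g+(1-\zeta_\tau)g'_\tau,\ \zeta_\tau k\big).
\]
In the transition layer $g-g'_\tau=O(\tau)$, so the new $a$ is bounded there
independently of $\tau$. The volume of the layer tends to zero, and so
\eqref{eq:extension} holds for small $\tau$.

By \eqref{eq:constraints}, in coordinates
\[
\mu\sqrt{\det g}=\pa_iV^i+O(a^2),\qquad
J_j\sqrt{\det g}=\pa_iV^i_j+O(a^2),\qquad |V|\leq Ca .
\]
In Case 1 we integrate by parts in $G$. With $Z=(N,X)$, the left side of
\eqref{eq:violation} is at most a constant times
\[
\|a\|_{L^3(G)}\|\pa Z\|_{L^{3/2}(G)}+\|a\|_{L^3(G)}^2\|Z\|_{L^3(G)}
+\|a\|_{L^2(\pa K)}\|Z\|_{L^2(\pa K)} .
\]
Now \eqref{eq:violation} follows, because $W^{1,3/2}(G)$ embeds in $L^3(G)$ and
has traces in $L^2(\pa K)$.

In Case 2 we extend $Z$ to $B_5$ with a comparable $W^{1,3/2}$ norm. The integral
over $B_5$ is estimated as above, now without a boundary term, since
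$\|a\|_{L^3(B_5)}\leq C\ep$. The integral over $K$ is at most
$C\|\mu\|_{L^{3/2}(K)}\|Z\|_{L^3(K)}$, because $|J|\leq\mu$ there. Subtracting
the two gives \eqref{eq:violation}.
\end{proof}

From now on $(g,k)$ are the extended data. Section \ref{sc:outside} applies to
them, with $A$ depending only on $\Lambda$. The next lemma replaces the energy
condition.

\begin{lemma}\label{lm:energy}
Let $N$ and $X$ be Lipschitz on $B_5\setminus\Omega$ with $|X|\leq N$. Suppose
that on $G$
\[
|\nabla N|+|\nabla X|\leq C\big(bN^{1/2}+|k|N\big),\qquad b\in L^2(G).
\]
If $\ep$ is small, then
\begin{equation}\label{eq:energy}
\int_{B_5\setminus\Omega}\big(\mu N+J(X)\big)\geq
-C\ep\int_G\big(b^2+N\big).
\end{equation}
\end{lemma}

\begin{proof}
The integrand is nonnegative on $K\setminus\Omega$. Let
$z=\|(N,X)\|_{W^{1,3/2}(G)}$, so that $\|N\|_{L^3(G)}\leq Cz$. Passing from
covariant to coordinate derivatives costs a term $CaN$. By Poincar\'e's and
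H\"older's inequalities and \eqref{eq:extension},
\[
z\leq C\big(\|b\|_{L^2(G)}\,z^{1/2}+\ep z+\|N\|_{L^1(G)}\big).
\]
Hence $z\leq C\int_G(b^2+N)$, and we apply \eqref{eq:violation}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:hoop}(b) and \ref{th:critical}]
\emph{The capacity is small.} Let $\psi^\infty$ be a smooth spinor that vanishes
on $B_5$ and is parallel of unit length outside $B_6$. Let $\mathcal X_0$ be the
space of smooth compactly supported spinors on $M$ that satisfy \eqref{eq:bc}.
Consider $\psi=c\,\psi^\infty+\phi$ with $\phi\in\mathcal X_0$ and
$c\in\{0,1\}$. Apply the Sobolev inequality on $\R^3\setminus K$ to $|\psi|-c$.
By \eqref{eq:kato} and \eqref{eq:extension},
\[
\big\||\psi|-c\big\|_{L^6(\R^3\setminus K)}\leq
C\|\hn\psi\|+C\ep\|\psi\|_{L^6(G)} .
\]
For small $\ep$ this gives
\begin{equation}\label{eq:L6}
\big\||\psi|-c\big\|_{L^6(\R^3\setminus K)}\leq C\big(\|\hn\psi\|+c\big).
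\end{equation}
Use Lemma \ref{lm:energy} with $N=|\psi|^2$, $X=X_\psi$ and $b=|\hn\psi|$.
Together with \eqref{eq:witten}, $\theta\leq0$ and \eqref{eq:L6}, it gives
\begin{equation}\label{eq:coercive}
\|\hn\psi\|^2\leq2\|\hD\psi\|^2+C\ep\,c .
\end{equation}

Let $\mathcal X$ be the completion of $\mathcal X_0$ in the norm $\|\hn\phi\|$.
Since $M$ is connected, \eqref{eq:L6} with $c=0$ and the Poincar\'e inequality
for $\hn$ on bounded parts of $M$ show that $\mathcal X$ embeds in
$H^1_{loc}(M)\cap L^6(M)$. By \eqref{eq:coercive} with $c=0$, the map
$\hD:\mathcal X\to L^2(M)$ has closed range.

Suppose that $\eta\in L^2(M)$ is orthogonal to the range. By (W2), $\eta$ is
smooth and satisfies \eqref{eq:bc} and $\hD\eta=0$. For a cutoff $\zeta_r$ at
radius $r$, \eqref{eq:coercive} gives
$\|\hn(\zeta_r\eta)\|\leq Cr^{-1}\|\eta\|\to0$, so $\eta=0$. Thus $\hD$ is onto.

We can therefore find $\phi\in\mathcal X$ such that $\psi=\psi^\infty+\phi$ solves
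$\hD\psi=0$. It is smooth and satisfies \eqref{eq:bc}, by (W2). The inequality
\eqref{eq:coercive} extends to $\phi\in\mathcal X$ by continuity, so
$\|\hn\psi\|^2\leq C\ep$. We do this for four choices of $\psi^\infty$ that are
orthonormal at infinity. Lemma \ref{lm:capacity} and \eqref{eq:extension} then
give
\begin{equation}\label{eq:ellsmall}
\ell\leq C\ep .
\end{equation}

\emph{The diameter is small.} Let $u$ be as in Section \ref{sc:outside}, with
$\rho>5$. Use Lemma \ref{lm:energy} with $N=|\nabla u|$, $X=\nabla u$ and
$b=|\cH|/|\nabla u|^{1/2}$. Note that $b\in L^2(W)$ by \eqref{eq:hessian}, and
that $\int_G|\nabla u|\leq C\|\nabla f\|\leq C$ by Lemma \ref{lm:hessian} and
\eqref{eq:ellsmall}. From \eqref{eq:hessian} we obtain
\[
\tfrac12\int_Wb^2\leq4\pi+C\ep\Big(\int_Wb^2+1\Big).
\]
So $\int_Wb^2\leq16\pi$ if $\ep$ is small. Lemma \ref{lm:diameter} and
\eqref{eq:ellsmall} now give $\diam_g\Omega\leq C\ep$. On the other hand
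$\diam_g\Omega\geq\Lambda^{-1/2}$ by \eqref{eq:elliptic}. For small $\ep$ this is
a contradiction.
\end{proof}

\section{The counterexample}

To prove Proposition \ref{pr:counter} we start from one data set with a trapped
sphere, make it small, and place it where the coordinates shrink all lengths.
The starting point follows Beig--\'O Murchadha \cite{BM}.

\begin{lemma}\label{lm:seed}
There are vacuum data $(g_*,k_*)$ on $\R^3$ that contain a sphere with
$\tr_Sk_*\pm H<0$, such that $k_*$ has compact support and
$\pa^\beta(g_*-\delta)=O(|x|^{-1-|\beta|})$ for all $\beta$.
\end{lemma}

\begin{proof}
For a metric $h$ let $q_h(v)=\int(8|\nabla v|^2+R_hv^2)\,dv_h$. The sphere
$\mathbb S^3$ carries a metric of negative scalar curvature \cite{Au}. There the
form $q$ is negative on a function that equals $1$ outside a small ball and
vanishes near its centre. Transplanting the support of this function gives a
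metric $h_1$ on $\R^3$, Euclidean outside $B_1$, such that $q_{h_1}$ takes a
negative value on $C_c^\infty$.

Let $h_s=(1-s)\delta+sh_1$. The number
$\inf_v q_{h_s}(v)/\|\nabla v\|_{L^2}^2$ depends continuously on $s$. Let
$s_*\in(0,1)$ be its first zero. For $s<s_*$ there is a positive solution of
$8\Delta u_s=R_{h_s}u_s$ with $u_s\to1$ at infinity. The metric $u_s^4h_s$ is
scalar flat. Outside $B_1$ the function $u_s$ is harmonic, with spherical means
$1+m_s/(2|x|)$.

We claim that $m_s\to\infty$ as $s\to s_*$. Otherwise, by Harnack's inequality,
a subsequence of $u_s$ converges to a positive solution $u$ for $h_{s_*}$ that
tends to $1$ at infinity. Then
$q_{h_{s_*}}(v)=8\int u^2|\nabla(v/u)|^2\geq c\|v\|_{L^6}^2$. Since
$8\|\nabla v\|_{L^2}^2\leq q_{h_{s_*}}(v)+C\|v\|_{L^6}^2$, this contradicts the
definition of $s_*$.

Harnack's inequality also gives $u_s=O(m_s)$ on $\pa B_2$, so that
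\[
u_s=1+\frac{m_s}{2|x|}+O\big(m_s|x|^{-2}\big),\qquad|x|\geq2 .
\]
After scaling by $m_s$, the data $(u_s^4h_s,0)$ thus converge smoothly, away
from the origin, to the time symmetric slice of the Schwarzschild space-time of
mass one. Pushing this slice slightly to the future near its throat produces a
slice through a round sphere with $\tr_Sk\pm H<0$. By Cauchy stability the same
compactly supported deformation works in the development of the scaled data,
when $s$ is close to $s_*$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:counter}]
The data $g_\lambda=g_*(\lambda x)$, $k_\lambda=\lambda k_*(\lambda x)$ are
vacuum and contain a trapped sphere of size $O(1/\lambda)$. They are uniformly
elliptic, and by scaling they tend to $(\delta,0)$ in
$H^s(B_1)\times H^{s-1}(B_1)$ for $1\le s<3/2$. This is the second statement.

For the first statement let
\[
Q(F)=\int_{\R^3}\big(|x|^{-1}|F|^2+|x|\,|\pa F|^2\big)\,dx .
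\]
Then $\|F\|_{H^{1/2}(B_1)}^2\leq CQ(F)$. To see this, split the integral
$\iint|F(x)-F(y)|^2|x-y|^{-4}\,dx\,dy$ according to whether $|x-y|$ is larger or
smaller than $\frac14\max(|x|,|y|)$. The two parts are bounded by the two terms
of $Q$. Moreover, $Q$ is invariant under $F\mapsto\lambda F(\lambda\,\cdot)$, and
$Q(\pa g_*)$ and $Q(k_*)$ are finite.

Let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ on $(-\infty,1]$ and
$\zeta=1$ on $[2,\infty)$. For $T\geq L\geq1$ define the diffeomorphism
\[
\Phi(x)=\beta(|x|)\,x,\qquad
\beta(r)=\exp\Big(-L\,\zeta\big(T^{-1}\log(1/r)\big)\Big).
\]
It is the identity for $r=|x|\geq e^{-T}$, and equals $e^{-L}x$ for
$r\leq e^{-2T}$. The metric
\[
\Phi^*\delta=\beta^2\Big(\delta+\big((1+r\beta'/\beta)^2-1\big)\,dr^2\Big)
\]
is bounded uniformly in $L$ and $T$, and is constant in each of these two
regions. Between them
$r|\pa\Phi^*\delta|+r^2|\pa^2\Phi^*\delta|\leq C_L/T$. The intermediate region
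has length $T$ in $\log r$, so
\[
Q(\pa\Phi^*\delta)\leq C_L/T .
\]

Now set $(g,k)=(\Phi^*g_\lambda,\Phi^*k_\lambda)$ and $\lambda'=e^{-L}\lambda$. For
$r\leq e^{-2T}$ we have
\[
g=e^{-2L}g_*(\lambda'x),\qquad k=e^{-L}\lambda'k_*(\lambda'x).
\]
For $r\geq e^{-2T}$ and large $\lambda$ we have $k=0$, and the derivatives of
order $j$ of $g-\Phi^*\delta$ are $O(\lambda^{-1}r^{-1-j})$, with constants
depending on $L$ and $T$. Consequently
\[
\limsup_{\lambda\to\infty}\Big(\|g-\delta\|_{L^2(B_1)}^2+Q(\pa g)+Q(k)\Big)
\leq Ce^{-3T}+C_L/T+Ce^{-2L}.
\]
Choosing first $L$, then $T$ and then $\lambda$ large gives \eqref{eq:counter},
and puts the trapped sphere inside $B_\ep$.
\end{proof}

\begin{thebibliography}{GHHP}

\bibitem[ABKK]{ABKK} B. Allen, E. Bryden, D. Kazaras and M. Khuri, \emph{Proof of
the spacetime Penrose inequality with suboptimal constant in the asymptotically
flat and asymptotically hyperboloidal regimes}, preprint (2025).

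\bibitem[AMO]{AMO} V. Agostiniani, L. Mazzieri and F. Oronzio, \emph{A Green's
function proof of the positive mass theorem}, Comm. Math. Phys. 405 (2024).

\bibitem[AL]{AL} X. An and J. Luk, \emph{Trapped surfaces in vacuum arising
dynamically from mild incoming radiation}, Adv. Theor. Math. Phys. 21 (2017).

\bibitem[Au]{Au} T. Aubin, \emph{M\'etriques riemanniennes et courbure},
J. Differential Geom. 4 (1970).

\bibitem[BC]{BC} R. Bartnik and P. Chru\'sciel, \emph{Boundary value problems for
Dirac-type equations}, J. Reine Angew. Math. 579 (2005); extended version, with
applications, arXiv:math/0307278.

\bibitem[BM]{BM} R. Beig and N. \'O Murchadha, \emph{Trapped surfaces due to
concentration of gravitational radiation}, Phys. Rev. Lett. 66 (1991).

\bibitem[BMM]{BMM} P. Bizo\'n, E. Malec and N. \'O Murchadha, \emph{Trapped
surfaces in spherical stars}, Phys. Rev. Lett. 61 (1988).

\bibitem[B]{B} H. Bray, \emph{Proof of the Riemannian Penrose inequality using
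the positive mass theorem}, J. Differential Geom. 59 (2001).

\bibitem[BKKS]{BKKS} H. Bray, D. Kazaras, M. Khuri and D. Stern, \emph{Harmonic
functions and the mass of 3-dimensional asymptotically flat Riemannian
manifolds}, J. Geom. Anal. 32 (2022).

\bibitem[Ch]{Ch} D. Christodoulou, \emph{The formation of black holes in general
relativity}, European Mathematical Society, 2009.

\bibitem[EL]{EL} B. Ettinger and H. Lindblad, \emph{A sharp counterexample to
local existence of low regularity solutions to Einstein equations in wave
coordinates}, Ann. of Math. 185 (2017).

\bibitem[F]{F} E. Flanagan, \emph{Hoop conjecture for black-hole horizon
formation}, Phys. Rev. D 44 (1991).

\bibitem[GHHP]{GHHP} G. Gibbons, S. Hawking, G. Horowitz and M. Perry,
\emph{Positive mass theorems for black holes}, Comm. Math. Phys. 88 (1983).

\bibitem[H1]{H1} M. Herzlich, \emph{A Penrose-like inequality for the mass of
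Riemannian asymptotically flat manifolds}, Comm. Math. Phys. 188 (1997).

\bibitem[H2]{H2} M. Herzlich, \emph{The positive mass theorem for black holes
revisited}, J. Geom. Phys. 26 (1998).

\bibitem[HKK]{HKK} S. Hirsch, D. Kazaras and M. Khuri, \emph{Spacetime harmonic
functions and the mass of 3-dimensional asymptotically flat initial data for the
Einstein equations}, J. Differential Geom. 122 (2022).

\bibitem[HI]{HI} G. Huisken and T. Ilmanen, \emph{The inverse mean curvature flow
and the Riemannian Penrose inequality}, J. Differential Geom. 59 (2001).

\bibitem[KR]{KR} S. Klainerman and I. Rodnianski, \emph{Rough solutions of the
Einstein-vacuum equations}, Ann. of Math. 161 (2005).

\bibitem[KRS]{KRS} S. Klainerman, I. Rodnianski and J. Szeftel, \emph{The bounded
$L^2$ curvature conjecture}, Invent. Math. 202 (2015).

\bibitem[L]{L} D. Lee, \emph{Geometric relativity}, Graduate Studies in
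Mathematics 201, American Mathematical Society, 2019.

\bibitem[LM]{LM} J. Luk and G. Moschidis, \emph{On the non-existence of trapped
surfaces under low-regularity bounds}, arXiv:2204.09855.

\bibitem[M]{M} E. Malec, \emph{Hoop conjecture and trapped surfaces in
nonspherical massive systems}, Phys. Rev. Lett. 67 (1991).

\bibitem[MW]{MW} O. Munteanu and J. Wang, \emph{Comparison theorems for 3D
manifolds with scalar curvature bound}, Int. Math. Res. Not. (2023).

\bibitem[P]{P} R. Penrose, \emph{Gravitational collapse and space-time
singularities}, Phys. Rev. Lett. 14 (1965).

\bibitem[SY]{SY} R. Schoen and S.-T. Yau, \emph{The existence of a black hole due
to condensation of matter}, Comm. Math. Phys. 90 (1983).

\bibitem[ST]{ST} H. Smith and D. Tataru, \emph{Sharp local well-posedness results
for the nonlinear wave equation}, Ann. of Math. 162 (2005).

\bibitem[S]{S} D. Stern, \emph{Scalar curvature and harmonic maps to $S^1$},
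J. Differential Geom. 122 (2022).

\bibitem[T]{T} K. Thorne, \emph{Nonspherical gravitational collapse: a short
review}, in Magic without magic, Freeman, 1972.

\bibitem[Wi]{Wi} E. Witten, \emph{A new proof of the positive energy theorem},
Comm. Math. Phys. 80 (1981).

\end{thebibliography}
\end{document}
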